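\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\G}{\mathbf{G}}
\newcommand{\Hb}{\mathbf{H}}
\newcommand{\Ht}{\widetilde{\mathbf{H}}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\p}{\mathfrak{p}}
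\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\gen}{gen}
\DeclareMathOperator{\spn}{spn}
\DeclareMathOperator{\herm}{herm}

\title[Representations in codimension two over totally real fields]{Representations of arbitrary quadratic forms in codimension two over totally real fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Fix a definite quadratic lattice of rank $n$ over a totally real field. We determine, up to a factor arbitrarily close to one, the number of its primitive representations of every lattice of rank at most $n-2$. No assumption is made on the minimum, the content, or the splitting of primes. The main term is a finite combination of Siegel masses for orthogonal and unitary groups. For large minimum this gives the local-global principle outside a thin family of Hermitian exceptions, and these exceptions occur. The proof combines the spectral gap, the determinant method, and the recently established zero-free half-plane for Hecke $L$-functions.
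\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a totally real number field with ring of integers $\cO$, and let $V$ be a totally positive definite quadratic space over $F$ of dimension $n\geq3$, with bilinear form $(\cdot,\cdot)$. Fix an $\cO$-lattice $L$ of full rank in $V$, scaled so that $(L,L)\subset\cO$. Given a totally positive definite lattice $\Lambda$ of rank $m<n$, a \emph{primitive representation} of $\Lambda$ by $L$ is an isometric embedding $\iota:\Lambda\to L$ with torsion-free cokernel. We write $r(\Lambda,L)$ for the number of these, $\disc(\Lambda)$ for the discriminant ideal, and
\[
\min(\Lambda)=\min_{x\in\Lambda\setminus\{0\}}\Tr_{F/\Q}(x,x).
\]
When $F=\Q$ we also speak of forms $q,Q$ in place of lattices $\Lambda,L$.

Let $\G=\SO(V)$ and let $\A$ be the ring of \emph{finite} adeles of $F$. The genus $\gen(L)=\G(\A)L$ consists of finitely many $\G(F)$-orbits, called classes, which are grouped into spin genera. Let $r(\Lambda,\spn(L))$ be the average of $r(\Lambda,L')$ over the classes in the spin genus of $L$, with weights $|\Aut L'|^{-1}$. Here and below, automorphisms are taken in $\G(F)$. This average can be computed from local data. The \emph{local-global principle} asks whether its positivity implies that of $r(\Lambda,L)$.

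\subsection{Representations of integers}
For $m=1$ the hardest case is $n=3$. Duke and Schulze-Pillot \cite{DSP} proved the local-global principle for large integers over $\Q$. Cogdell, Piatetski-Shapiro and Sarnak \cite{Cog} treated totally real fields, in connection with Hilbert's eleventh problem. Linnik's earlier ergodic method \cite{Lin,EMV} requires a splitting condition at a fixed prime.

\subsection{Representations of quadratic forms}
Hsia, Kitaoka and Kneser \cite{HKK} established the principle for $n\geq 2m+3$ and large $\min(\Lambda)$. Ellenberg and Venkatesh \cite{EV} reached bounded codimension by means of unipotent dynamics. Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW} obtained an effective theorem over $\Q$ for $n-m\geq3$. In codimension two the stabilizer of a representation is a torus, and Kim, Wieser and Yang state the following for $F=\Q$.

\begin{conj}[\cite{KWY1,KWY2}]\label{conj}
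Let $m=n-2$. If $\min(\Lambda)$ is large in terms of $L$, then $r(\Lambda,\spn(L))>0$ implies $r(\Lambda,L)>0$.
\end{conj}

They prove it for $F=\Q$, $n=4$ and primitive binary $q$, provided that two fixed primes split in $\Q(\sqrt{-\disc(q)\disc(Q)})$. Under these hypotheses they also show $r(q,Q)\gg r(q,\spn(Q))$. Before that, Schulze-Pillot \cite{SP} had handled a positive proportion of the binary forms of a given discriminant. K.-S.~Kim \cite{Kim} has recently proved the related mixing conjecture of Michel and Venkatesh without splitting conditions.

We remove all hypotheses on $\Lambda$, including the one on its minimum, in every rank and over every $F$. The spin genus then no longer gives the right main term: one must account for short vectors and for Hermitian structures. Both are described by the next definition. Fix an embedding $F\subset\R$ and put $V_\C=V\otimes_F\C$.

\begin{definition}
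A subspace $U\subset V_\C$ is \emph{special} if either
\begin{itemize}
\item $U$ is defined over $F$ and $\dim U\geq2$ \textup{(}orthogonal type\textup{)}, or
\item $U\neq0$ is totally isotropic and defined over a quadratic extension of $F$ \textup{(}unitary type\textup{)}.
\end{itemize}
Let $V_U\subset V$ be the subspace with complexification $U+\overline U$. Let $\Hb_U<\G$ be the $F$-group of elements that preserve $U$ and $\overline U$ and fix $V_U^\perp$ pointwise.
\end{definition}

Thus $\Hb_U$ is either $\SO(V_U)$ or the unitary group of a Hermitian structure on $V_U$. Let $\Ht_U$ be the simply connected cover of its derived group. For $L'\in\gen(L)$, let $r(\Lambda,L',U)$ count the primitive representations $\iota$ of $\Lambda$ by $L'$ with $\SO(\iota(\Lambda)^\perp)\subset\Hb_U$. The \emph{marked spin genus} of $(L',U)$ is
\[
\cG=\{(\gamma hL',\gamma U):\gamma\in\G(F),\ h\in\Ht_U(\A)\}.
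\]
It consists of finitely many $\G(F)$-orbits of pairs $(L'',U'')$. Let $r(\Lambda,\cG)$ be the average of $r(\Lambda,L'',U'')$ over them, with weights $|\Aut(L'',U'')|^{-1}$. For $U=V_\C$ this is $r(\Lambda,\spn(L'))$. In general it is given by a mass formula, see Remark~\ref{rem:mass}.

\begin{theorem}\label{thm:main}
For every $\varepsilon\in(0,1)$ there are finitely many marked spin genera $\cG_i$, with proper subspaces as markings, and numbers $c_i\in\Q$ with the following property. Put
\[
\rho(\Lambda)=r(\Lambda,\spn(L))+\sum_i c_i\,r(\Lambda,\cG_i).
\]
Then every lattice $\Lambda$ of rank $m\leq n-2$ satisfies
\[
(1-\varepsilon)\rho(\Lambda)\leq r(\Lambda,L)\leq(1+\varepsilon)\rho(\Lambda).
\]
In particular, $L$ primitively represents $\Lambda$ if and only if $\rho(\Lambda)>0$.
\end{theorem}

The image of a representation counted by $r(\Lambda,L',U)$ contains $L'\cap V_U^\perp$. So for large $\min(\Lambda)$ only Hermitian structures on all of $V$ contribute to the sum, and we can say more. A \emph{complex structure} on a lattice is a skew-adjoint endomorphism $J$ whose square is a non-zero scalar. For $m=n-2$, let $\herm(\Lambda)$ be the least operator norm, with respect to the trace form, of a complex structure $J$ on $\Lambda$ with $F[J]\cong F(\sqrt{-\det\Lambda\det L})$. Set $\herm(\Lambda)=\infty$ if there is none. This is always the case for odd $n$.

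\begin{theorem}\label{thm:main2}
There are $c,C>0$, depending on $L$, such that the following hold for all $\Lambda$ of rank $n-2$.
\begin{enumerate}
\item If $M=\min\{\min(\Lambda),\herm(\Lambda)\}\geq C$, then
\[
r(\Lambda,L)=r(\Lambda,\spn(L))\big(1+O_L(e^{-c\log M/\log\log M})\big).
\]
\item Suppose that $\min(\Lambda)\geq C$ and $r(\Lambda,\spn(L))>0$, but $r(\Lambda,L)=0$. Then $n$ is even, $\herm(\Lambda)\leq C$, and $\disc(\Lambda)$ has at most $n/2$ distinct prime factors of norm greater than $C$. If $\gen(L)=\spn(L)$, it has at most $n/2-1$.
\end{enumerate}
\end{theorem}

Hence Conjecture~\ref{conj} holds for odd $n$ over every totally real field. In the setting of \cite{KWY1,KWY2} we obtain:

\begin{cor}\label{cor}
Let $Q$ be a positive definite quaternary form over $\Z$. Then $r(q,Q)=(1+o(1))\,r(q,\spn(Q))$ for binary $q$ with $\min(q)\to\infty$, provided that $q$ is primitive or $\disc(Q)$ is not a square. In general, a form of large minimum that is primitively represented by $\spn(Q)$ but not by $Q$ equals $aq_0$, where $q_0$ lies in one of finitely many classes and the integer $a$ has at most two distinct prime factors greater than $C$.
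\end{cor}

The unitary terms in Theorem~\ref{thm:main} cannot be omitted, and the bound $n/2-1$ is attained:

\begin{proposition}\label{prop:example}
Let $n\geq4$ be even and let $p_1,\dots,p_{n/2-1}$ be distinct primes congruent to $1$ modulo $4$. Put
\[
Q=x_1^2+\dots+x_{n-3}^2+3y^2+2yz+4z^2+11w^2,\qquad q=\sum_i p_i(u_i^2+v_i^2).
\]
Then $r(q,\spn(Q))>0$ and $r(q,Q)=0$. So Conjecture~\ref{conj} fails for even $n$.
\end{proposition}

All the results above, apart from Proposition~\ref{prop:example}, rely on the following recent theorem.

\begin{theorem}[\cite{OAI} for $F=\Q$, \cite{Liu} in general]\label{thm:Z}
There is $\theta=\theta(F)\in[\frac12,1)$ such that $L(s,\chi)\neq0$ for $\operatorname{Re}s>\theta$ and all quadratic Hecke characters $\chi$ of $F$.
\end{theorem}

Over $\Q$ one may take $\theta=7/8$. Both references are preprints. We use the theorem only to find small split primes in \eqref{eq:primes}, for which the generalized Riemann hypothesis would also suffice. Unlike \cite{DSP,ELMW}, we do not obtain a power saving.

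The proof follows Linnik's method in playing a large deviation estimate against a non-concentration estimate. Averaging over products of translations at many split primes supplied by Theorem~\ref{thm:Z}, and bounding high moments of the average, are ideas of Kim \cite{Kim}. For non-concentration, \cite{KWY2,Kim} count pairs of representations. We prove instead a quantitative Zariski density statement, by intersecting a subvariety with its Hecke translates as in work on the Andr\'e--Oort conjecture \cite{Edi,KY}. The determinant method \cite{BP,HB} then shows that the representations are spread out modulo most primes. That badly distributed sets must be algebraic is a principle of Helfgott--Venkatesh \cite{HV} and Walsh \cite{Wal}.

\section{Equidistribution of periods}\label{sec:periods}

In this section we state an equidistribution theorem and deduce the results of the introduction from it.

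\subsection{Special subspaces of small height}
Implied constants, and unspecified positive exponents written $\star$, depend only on $F$ and $\gen(L)$. Except in \S\S\ref{sec:deduce}--\ref{sec:exceptions}, the letter $L$ stands for any lattice in this genus. Put $\|v\|^2=\Tr_{F/\Q}(v,v)$. As there are finitely many classes, $|\Aut L|\ll1$, and $L$ contains a basis of $V$ of bounded norm that spans a sublattice of bounded index.

A vector, endomorphism or other tensor has \emph{size at most $R$} if its norm is at most $R$ and its product with some positive integer $\leq R$ is integral with respect to $L$. For $R\geq2$ there are at most $R^\star$ such tensors of a given type. By Cramer's rule, a homogeneous linear system in boundedly many unknowns with coefficients of size $\leq R$ has an integral basis of solutions of size $\leq R^\star$. This holds regardless of the number of equations.

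A special line $\ell$ is defined over a totally imaginary quadratic extension $K$ of $F$, and $\Hb_\ell$ is the torus $\SO(V_\ell)$. Every special subspace contains a special line. Let $\cB(L,R)$ be the set of self-adjoint or skew-adjoint $B\in\End_\cO(L)$ with $\|B\|\leq R$. Suppose that such a $B$ acts on $\ell$ by $\beta$. Then $\beta$ is an algebraic integer with conjugates bounded by $R$. Either $\beta\in F$ and the $\beta$-eigenspace is defined over $F$, or $B$ is skew, $\overline\beta=-\beta\neq0$, and the eigenspace is totally isotropic and defined over $K$. Therefore, for special $U_0$, the space
\[
U_R(U_0,L)=\bigcap\{E: E\supset U_0\text{ is an eigenspace of some }B\in\cB(L,R)\}
\]
is special, and its group contains $\Hb_{U_0}$. It decreases from $V_\C$ at $R=0$ to $U_0$ for large $R$. A self-adjoint or skew-adjoint $B$ that is scalar on $U_0$ is scalar on $\overline{U_0}$ and preserves $V_{U_0}^\perp$, so it commutes with $\Hb_{U_0}$. In particular
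\begin{equation}\label{eq:inv}
U_R(U_0,xL)=U_R(U_0,L)\qquad(x\in\Hb_{U_0}(\A)).
\end{equation}

\begin{lemma}\label{lem:height}
Let $R\geq2$ and $U=U_R(U_0,L)$.
\begin{enumerate}
\item Some $B_U\in\cB(L,R^\star)$ vanishes on $V_U^\perp$ and has $U$ as the eigenspace of an eigenvalue $\beta_U\neq0$.
\item The number $h_U$ of $\Hb_U(F)$-orbits in $\Hb_U(\A)L$ is at most $R^\star$.
\item If a special line $\ell$ has $V_\ell$ spanned by vectors of $L$ of norm $\leq R$, then $U_{R^\star}(\ell,L)=\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The space $U$ is the common kernel of at most $n$ operators $B_i-\beta_i$. Let $\Pi$ be the projection onto $U$ that is orthogonal for the Hermitian form $(x,\overline y)$. If all $\beta_i$ lie in $F$, then $\Pi$ has size $\leq R^\star$ by Cramer's rule, and we take a multiple of $\Pi$. Otherwise, say $\overline{\beta_1}=-\beta_1\neq0$. Each $\beta_i$ lies in $\cO$ or in $\beta_1^{-1}\cO$, so $\Pi=X_1+\beta_1X_2$ with $X_1,X_2\in\End(V)$ of size $\leq R^\star$. Take a multiple of $\beta_1(\Pi-\overline\Pi)=2\beta_1^2X_2$. In both cases
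\begin{equation}\label{eq:proj}
2\beta_U^2\Pi=B_U^2+\beta_UB_U.
\end{equation}

(2) Applying $B_U^2-\beta_U^2$ to a short basis gives $w_1,\dots,w_n\in L$ of norm $\leq R^\star$ that span $V_U^\perp$. Every $L'\in\Hb_U(\A)L$ contains them and is preserved by $B_U$. Choose $\gamma\in\G(F)$ taking $L'$ to one of a fixed set of class representatives. The tuple $(\gamma L',\gamma B_U\gamma^{-1},\gamma w_1,\dots,\gamma w_n)$ takes at most $R^\star$ values, and it determines the $\Hb_U(F)$-orbit of $L'$.

(3) If $u,v$ span $V_\ell$, then $\ell$ is an eigenspace of $x\mapsto(u,x)v-(v,x)u$.
\end{proof}

\subsection{The equidistribution theorem}
For $\Hb=\Hb_U$ or $\Ht_U$, the quotient $[\Hb]=\Hb(F)\backslash\Hb(\A)$ is compact, and we integrate against its invariant probability measure. A \emph{test function} on $[\Hb_U]$ is a real function that is right-invariant under the stabilizer of $L$. The operator
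\[
\Av_U\phi(x)=\int_{[\Ht_U]}\phi(hx)\,dh
\]
commutes with right translations. It is the conditional expectation onto the functions on the compact abelian group $\pi_0(\Hb_U)$, the quotient of $\Hb_U(\A)$ by $\Hb_U(F)$ and the image of $\Ht_U(\A)$.

We regard Hecke characters $\chi$ of $F$ with $\chi^2=1$ as functions on $[\G]$ through the spinor norm. Let $\ell\subset U$ be a special line with field $K$, and let $\chi_K$ be the character of $K/F$. If $U$ is of orthogonal type and $\dim U\geq3$, the spinor norm identifies $\pi_0(\Hb_U)$ with $\A^\times/F^\times_{+}\A^{\times2}$, where $F_+^\times$ is the group of totally positive elements \cite[91:6, 101:8]{OM}. The spinor norms of $\Hb_\ell(\A)$ are the norms from $K$, so by class field theory their image is $\ker\chi_K$. If $U$ is of unitary type, then $\Hb_U=\Ht_U\rtimes\Hb_\ell$. Hence
\begin{equation}\label{eq:char}
\int_{[\Hb_\ell]}\chi\Av_U\phi=
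\begin{cases}
\int_{[\Hb_U]}(\chi+\chi\chi_K)\phi&\text{in orthogonal type, }\dim U\geq3,\\
\int_{[\Hb_U]}\chi\phi&\text{in unitary type.}
\end{cases}
\end{equation}

\begin{theorem}\label{thm:periods}
There are $A>1$ and $c>0$ such that the following holds for all large $R$, with $\delta(R)=e^{-c\log R/\log\log R}$. Let $U_0$ be a special subspace other than a plane of orthogonal type. If $U=U_R(U_0,L)$ equals $U_{R^A}(U_0,L)$, then every test function $\phi$ on $[\Hb_U]$ satisfies
\[
\Big|\int_{[\Hb_{U_0}]}(\phi-\Av_U\phi)\Big|\ll\delta(R)\|\phi\|_\infty.
\]
\end{theorem}

The proof occupies \S\S\ref{sec:stages}--\ref{sec:count}.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:deduce}
Let $\iota$ be a primitive representation of $\Lambda$ by $L'\in\gen(L)$, and put $P=\iota(\Lambda)^\perp$. If $\dim P\geq3$, its \emph{core} is $P_\C$, with weight $1$. If $\dim P=2$, it has two cores, the isotropic lines of $P_\C$, each with weight $\frac12$. In either case a core $U_0$ is special and $\Hb_{U_0}=\SO(P)$ is the stabilizer of $\iota$. For a $\G(F)$-invariant function $\varphi(L',U_0)$ define
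\[
\langle\varphi\rangle=\sum_{L'\in\G(F)\backslash\gen(L)}\frac{|\Aut L|}{|\Aut L'|}\sum_{(\iota,U_0)}\varphi(L',U_0),
\]
where cores are counted with their weights. Up to a constant factor, this is a sum over the $\G(F)$-classes of triples $(L',\iota,U_0)$, weighted by the inverse orders of their stabilizers. These classes fall into \emph{packets} $\{(xL',\iota,U_0):x\in\Hb_{U_0}(\A)\}$, and on each packet the weights are proportional to Haar measure. So $\langle\varphi\rangle$ is a combination of the integrals $\int_{[\Hb_{U_0}]}\varphi(xL',U_0)\,dx$, with positive coefficients independent of $\varphi$.

Let $f$ be the indicator function of the class of $L$, and put $f_U(L')=\int_{[\Ht_U]}f(hL')\,dh\in\Q$. Then
\[
\langle f\rangle=r(\Lambda,L),\qquad\langle f_{V_\C}\rangle=r(\Lambda,\spn(L)).
\]
Suppose that Theorem~\ref{thm:periods} applies to $(U_0,L',R)$. The function $x\mapsto f_U(xL')$ factors through a quotient of $\pi_0(\Hb_U)$ of order at most $h_U$. Its non-zero values are $\gg h_U^{-1}$, and it is non-zero wherever $f(xL')$ is. Its integral over $[\Hb_{U_0}]$ is thus either $\gg h_U^{-2}$, or zero together with that of $f(xL')$. In both cases
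\begin{equation}\label{eq:relative}
\int_{[\Hb_{U_0}]}f(xL')\,dx=\big(1+O(h_U^2\delta(R))\big)\int_{[\Hb_{U_0}]}f_U(xL')\,dx.
\end{equation}

Put $R_0=0$, choose $R_1$ large, and put $R_{j+1}=e^{R_j}$ for $j\geq1$. For any special $U_0$, counting dimensions gives a least $j\leq n-1$ with $U_{R_j}(U_0,L')=U_{R_{j+1}}(U_0,L')$. Call this space $U$ and define
\[
\varphi(L',U_0)=f_U(L'),\qquad\rho(\Lambda)=\langle\varphi\rangle.
\]
By \eqref{eq:inv}, $U$ is constant on each packet. Apply \eqref{eq:relative} with $R=R_{j+1}^{1/A}\geq R_j$. We have $h_U\ll1$ if $j=0$ and $h_U\leq R_j^\star$ otherwise, so the relative error is at most $\varepsilon$ once $R_1$ is large. Summing over packets gives the inequalities of the theorem.

It remains to put $\rho$ in the required form. Let $\mathcal U(L')$ be the finite set of special subspaces that are intersections of eigenspaces of elements of $\cB(L',R_n)$. Define $\kappa(L',U')\in\Q$ for $U'\in\mathcal U(L')$, by downward induction, through
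\begin{equation}\label{eq:mobius}
\varphi(L',U')=\sum_{U''\in\mathcal U(L'),\ U''\supset U'}\kappa(L',U''),
\end{equation}
and set $\kappa=0$ elsewhere. Then \eqref{eq:mobius} holds for every special $U'$, because neither side changes when $U'$ is replaced by $U_{R_n}(U',L')$.

Now replace $L'$ by $hL'$ with $h\in\Ht_{U'}(\A)$. The elements of $\cB(L',R_n)$ that are scalar on $U'$ do not change. Neither do the numbers $f_U(L')$ for $U\supset U'$, since $\Ht_{U'}$ maps to $\Ht_U$. So $\kappa(hL',U')=\kappa(L',U')$. As $\kappa$ is also $\G(F)$-invariant, it is constant on marked spin genera, and it vanishes on all but finitely many of them.

The weighted number of pairs $(\iota,U_0)$ with $U_0\subset U'$ is $\omega(U')\,r(\Lambda,L',U')$, where $\omega=1$ in orthogonal type and $\omega=\frac12$ in unitary type. Therefore
\[
\rho(\Lambda)=\sum_{(L',U')\bmod\G(F)}\frac{|\Aut L|}{|\Aut(L',U')|}\,\omega(U')\,\kappa(L',U')\,r(\Lambda,L',U').
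\]
The terms with $U'=V_\C$ add up to $\langle f_{V_\C}\rangle$. Grouping the others by marked spin genus completes the proof.\qed

\begin{remark}\label{rem:mass}
The following is not needed in the proofs. If $\cG$ is the marked spin genus of $(L',U)$, then $r(\Lambda,\cG)=\int_{[\Ht_U]}r(\Lambda,hL',U)\,dh$. The reason is that $\Hb_U(F)$ has finite index in the common stabilizer of $U$ and $L'\cap V_U^\perp$ in $\G(F)$. One may expand this integral in characters of $\pi_0(\Hb_U)$ and unfold it as in Siegel's formula. Each $\Hb_U(F)$-orbit of embeddings of $\Lambda$ then contributes a product of local densities for each of the at most two characters that are trivial on $\SO(P)(\A)$.
\end{remark}

\subsection{Forms of large minimum}\label{sec:exceptions}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
Write a primitive representation as $\Lambda=L'\cap W$, with $P=W^\perp$ and core $\ell$. The field of $\ell$ is $K=F(\sqrt{-\det\Lambda\det L})$. Suppose that $U_R(\ell,L')\neq V_\C$. Then a non-scalar $B\in\cB(L',R)$ acts on $\ell$ by some $\beta$. Put $B'=B-\beta$ if $B$ is self-adjoint, and $B'=B^2-\beta^2$ if $B$ is skew. Then $B'$ kills $P$ and maps $L'$ into $\Lambda$. If $B'\neq0$, applying it to a short basis gives $\min(\Lambda)\ll R^4$. If $B'=0$, then $B$ is a complex structure on $L'$ preserving $\Lambda$, and $\herm(\Lambda)\leq R$.

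For large $M$ it follows that $U_{M^{1/5}}(\ell,L')=V_\C$ for all representations by the genus. Now (1) follows by summing \eqref{eq:relative}, with $R^A=M^{1/5}$, over the packets.

For (2), use \eqref{eq:relative} to fix $R$ such that a packet with $U_R(\ell,L')=V_\C$ meets the class of $L$ whenever it meets $\spn(L)$. Let $N$ be a positive integer divisible by $2\disc(L)$ and by every non-zero element of $\cO$ with conjugates bounded by $R^2$. Let $\Lambda=L'\cap W$ be as in (2), with $L'\in\spn(L)$. Let $\Sigma$ be the set of primes that divide $\disc(\Lambda)$ but not $N$.

Choose a reflection $\sigma$ in a vector of $P$. For $I\subset\Sigma$, let $L_I$ be the lattice equal to $\sigma L'_\p$ at $\p\in I$ and to $L'_\p$ elsewhere. Then $L_I\cap W=\Lambda$. Also $L_I=\prod_{\p\in I}g_\p L'$, where $g_\p\in\G(F_\p)$ is $\sigma$ times a reflection preserving $L'_\p$. The sets $I$ with $\prod_{\p\in I}\chi_K(g_\p)=1$ form a group $\mathcal I$ under symmetric difference, of order at least $2^{|\Sigma|-1}$. If $\gen(L)=\spn(L)$, let $\mathcal I$ instead consist of all subsets of $\Sigma$.

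For $I\in\mathcal I$ the packet of $L_I$ meets $\spn(L)$ but misses the class of $L$. By the first paragraph, $L_I$ has a complex structure $J_I$ of norm $\leq R$ that acts on $\ell$ by some $\beta_I$. In particular $n$ is even and $\herm(\Lambda)\leq R$. The isometry
\[
e_I=J_\emptyset J_I/(\beta_\emptyset\beta_I)
\]
is the identity on $P$, and $Ne_I\Lambda\subset\Lambda$. Let $\Lambda^+$ be the orthogonal projection of $L'$ to $W$. We claim that
\begin{equation}\label{eq:flip}
N(e_I-1)\Lambda_\p^+\subset\Lambda_\p\quad(\p\notin I),\qquad N(e_I+1)\Lambda_\p^+\subset\Lambda_\p\quad(\p\in I).
\end{equation}
The first inclusion holds because $N(e_I-1)$ preserves $L'_\p$ and kills $P$. For the second, argue in the same way with $\sigma J_I\sigma$ in place of $J_I$. This map preserves $L'_\p$, and it equals $J_I$ on $W$ and $-J_I$ on $P$.

By \eqref{eq:flip}, the operator $N^2(e_Ie_{I'}-e_{I\triangle I'})$ maps $\Lambda^+$ into $\Lambda$. Its norm is bounded and $\Lambda^+$ is spanned by bounded vectors, so it vanishes when $\min(\Lambda)$ is large. Thus $I\mapsto e_I$ is a homomorphism. It is injective by \eqref{eq:flip}: for $\p\in\Sigma$ the lattice $\Lambda_\p^+$ is the dual of $\Lambda_\p$, so it is strictly larger than $\Lambda_\p$. The relation $e_I^2=1$ says that $J_I$ commutes with $J_\emptyset$. Hence the $e_I$ are commuting involutions of $W$, viewed through $J_\emptyset$ as a $K$-vector space of dimension $n/2-1$. So $|\mathcal I|\leq2^{n/2-1}$, which gives both bounds on $|\Sigma|$.
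\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Write $q=aq_0$ with $q_0$ primitive. A complex structure $J$ on $q$ generates $\Q(\sqrt{-\disc(q)})$ and lies in the quadratic order attached to $q_0$. So $\herm(q)=\infty$ unless $\disc(Q)$ is a square, and always $\herm(q)\gg\disc(q_0)^{1/2}\gg\min(q_0)$. Now apply Theorem~\ref{thm:main2}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
The forms $3y^2+2yz+4z^2$ and $y^2+11z^2$ lie in one genus, so $Q$ is locally equivalent to $\langle1,\dots,1,11,11\rangle$. Its local spinor norm groups contain all units, so its genus is a single spin genus \cite[92:5, 93:20, 102:9]{OM}. Put $N=\prod p_i$. Over $\Z_p$ with $p\nmid N$, the form $q$ is a sum of $n-2$ squares. For $p\mid N$ we have $q\cong\langle1,\dots,1,p,p\rangle$, and $\langle1,1,11,11\rangle$ is a sum of two hyperbolic planes, each of which represents $p$ primitively. Hence $r(q,\spn(Q))>0$.

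Suppose that the lattice $\Lambda$ of $q$ lies primitively in the lattice $L$ of $Q$, with orthogonal complement $\Lambda'$. For $p\nmid N$ we have $L_p=\Lambda_p\oplus\Lambda'_p$. For $p\mid N$, the quotient $L_p/(\Lambda_p\oplus\Lambda'_p)$ is the graph of an anti-isometry between the discriminant groups of $\Lambda_p$ and $\Lambda_p'$. So $\Lambda'$ has discriminant group $(\Z/11N)^2$, which forces $\Lambda'\cong\langle11N,11N\rangle$.

Choose a quarter turn of $\Lambda'$. The discriminant group of $\langle p_i,p_i\rangle$ has exactly two skew maps of square $-1$, and they are induced by the two quarter turns. For each $i$, choose the one that matches our choice on $\Lambda'$ under the anti-isometry. Together these quarter turns define an isometry $J$ of $L$ with $J^2=-1$. It permutes the $2(n-3)$ vectors of length one in orbits of size four. This is impossible for even $n$.
\end{proof}

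\section{Equidistribution in stages}\label{sec:stages}

We reduce Theorem~\ref{thm:periods} to the case of a torus whose height is not much larger than $R$.

\begin{proposition}\label{prop:key}
There are $A>1$ and $c>0$ such that the following holds for large $R$, with $D=\exp((\log R)^2)$. Let $\ell$ be a special line with
\[
U:=U_R(\ell,L)=U_{R^A}(\ell,L)\qquad\text{and}\qquad U_D(\ell,L)=\ell.
\]
Then for all test functions $\phi$ on $[\Hb_U]$ and all Hecke characters with $\chi^2=1$,
\[
\Big|\int_{[\Hb_\ell]}\chi\cdot(\phi-\Av_U\phi)\Big|\ll\delta(R)\|\phi\|_\infty.
\]
\end{proposition}

We shall compare the periods of two nested groups by finding one torus that equidistributes in both.

\begin{lemma}\label{lem:aux}
Let $R\geq2$ and $U=U_R(U_0,L)$, and suppose that $\Hb_U$ is not a torus. There is a special line $\ell\subset U$ with $U_{R^\star}(\ell,L)=\ell$ and $U_r(\ell,L)=U_r(U_0,L)$ for all $r\leq R$. If $U$ is of orthogonal type, we may also arrange that the field of $\ell$ ramifies at a prime $\p_0\nmid2$ at which $L\cap V_U$ is unimodular.
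\end{lemma}

\begin{proof}
At most $R^\star$ eigenspaces of elements of $\cB(L,R)$ fail to contain $U$. For each of them, and for the zero subspace, choose a linear form $\lambda$ that vanishes on it but not on $U$. The spaces $U_r$ agree as soon as no $\lambda$ vanishes on $\ell$. We use the fact that a non-zero polynomial of degree $e$ does not vanish identically on a grid with $e+1$ points per side.

In unitary type, let $\ell$ be spanned by $z=(B_U^2+\beta_UB_U)x$ with $x\in L$. By \eqref{eq:proj}, $\prod_\lambda\lambda(z)$ is a non-zero polynomial in the $\Z$-coordinates of $x$. So it is non-zero at some $x$ with $\|x\|\leq R^\star$. The plane $V_\ell$ is spanned by $B_Ux$ and $B_U^2x$.

In orthogonal type, choose $\p_0\nmid2\beta_U\disc(L)$ of norm $\leq R^\star$. Then $B_UL_{\p_0}=(L\cap V_U)_{\p_0}$ is unimodular of rank $\geq3$, so it contains two vectors whose Gram determinant is a uniformizer. Put $u=B_Ux$ and $v=B_Uy$, with $(x,y)\in L^2$ in a residue class modulo $(\mathrm N\p_0)^2$ that ensures this property for $u,v$. Put $w_\lambda=\lambda(u)v-\lambda(v)u$. No hyperplane of $U$ is totally isotropic, so $(w_\lambda,w_\lambda)$ is a non-zero quartic polynomial in $(x,y)$. Choose $x,y$ of norm $\leq R^\star$ at which none of these polynomials vanishes. Then each $\ker\lambda$ meets $\C u+\C v$ in a non-isotropic line, and we let $\ell$ be an isotropic line of this plane.

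In both cases Lemma~\ref{lem:height}(3) gives $U_{R^\star}(\ell,L)=\ell$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:periods}, assuming Proposition~\ref{prop:key}]
Write $U(r)=U_r(U_0,L)$, and call $r\geq2$ \emph{stable} if $U(r)=U(r^A)$. If $U(r)$ is a plane of orthogonal type, then $U_0$ is a line in it, and $U(r^\star)=U_0$ by Lemma~\ref{lem:height}. After increasing $A$, this cannot happen for stable $r$. Since $\dim U(r)$ drops at most $n-1$ times, there are stable numbers $S_0=R,S_1,S_2,\dots$ with $S_i^2\leq S_{i+1}\leq S_i^{2A^n}$. Put $\Hb_i=\Hb_{U(S_i)}$. These groups decrease, change at most $n$ times, and eventually equal $\Hb_{U_0}$.

We may assume $\Av_U\phi=0$ and $\|\phi\|_\infty\leq1$. For $\Hb\subset\Hb_0$ put
\[
\Phi(\Hb)=\sup_{\chi^2=1}\Big|\int_{[\Hb]}\chi\phi\Big|.
\]
Then $\Phi(\Hb_0)=0$, so it suffices to show that
\begin{equation}\label{eq:step}
\Phi(\Hb_{i+1})\leq2\Phi(\Hb_i)+O(\delta(R))\qquad\text{whenever }\Hb_{i+1}\neq\Hb_i.
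\end{equation}

If $U(S_{i+1})$ is a line, call it $\ell$. Otherwise take $\ell$ from Lemma~\ref{lem:aux} at scale $S_{i+1}^A$. For large $R$, Proposition~\ref{prop:key} applies to $\ell$ at both scales $S_i$ and $S_{i+1}$. At scale $S_i$, together with \eqref{eq:char}, it gives
\[
\Phi(\Hb_\ell)\leq2\Phi(\Hb_i)+O(\delta(R)).
\]
This proves \eqref{eq:step} if $\Hb_{i+1}=\Hb_\ell$. Otherwise we claim that scale $S_{i+1}$ gives $\Phi(\Hb_{i+1})\leq\Phi(\Hb_\ell)+O(\delta(R))$. In unitary type this is immediate from \eqref{eq:char}. In orthogonal type, every unit at $\p_0$ is the spinor norm of an element of $\Hb_{i+1}(F_{\p_0})$ that stabilizes $L$. So $\int_{[\Hb_{i+1}]}\chi\phi=0$ whenever $\chi$ ramifies at $\p_0$. As $\chi_K$ ramifies there, at most one of the two terms in \eqref{eq:char} is non-zero. The claim follows, and with it \eqref{eq:step}.
\end{proof}

\section{Applying the spectral gap}\label{sec:gap}

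From now on we work in the setting of Proposition~\ref{prop:key}. The constant $A$ is chosen first, and $R$ is then taken large. Write $\T=\Hb_\ell$, $\Hb=\Hb_U$, $\Ht=\Ht_U$ and $\Av=\Av_U$. Let $K$ be the field of $\ell$, let $\mu$ be the measure on $[\Hb]$, and let $\cK=\prod\cK_\p$ be the stabilizer of $L$ in $\Hb(\A)$. We may assume that $\Hb$ is not a torus, that $\Av\phi=0$, and that $|\phi|\leq1$.

The variety $Z$ of isotropic lines in $U$ is a smooth quadric or a projective space, of dimension $d$ with $1\leq d<n$. The group $\Ht(\C)$ acts transitively on it. Lemma~\ref{lem:height} provides $B_U\in\cB(L,R^\star)$ and $B_\ell\in\cB(L,D^\star)$, and $B_\ell$ spans the Lie algebra of $\T$.

\subsection{Split primes}
Put $Y=(\log R)^{C_0}$, where $C_0=1000n/(1-\theta)$. Let $\cP$ be the set of primes $\p\nmid2\beta_U^2\beta_\ell^2\disc(L)$ of $F$ that split in $K$ and satisfy $Y/2<\mathrm N\p\leq Y$. The conductor of $\chi_K$ has norm at most $D^\star$. Theorem~\ref{thm:Z} and the explicit formula \cite[Ch.~5]{IK} give
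\[
\sum_{\mathrm N\p\leq y}\chi_K(\p)\log\mathrm N\p\ll y^\theta\log^2(Dy).
\]
Only $O(\log D)$ primes divide $2\beta_U^2\beta_\ell^2\disc(L)$. By the prime ideal theorem for $F$,
\begin{equation}\label{eq:primes}
|\cP|\gg Y/\log Y.
\end{equation}

For $\p\in\cP$ fix an embedding $K\subset F_\p$ and a uniformizer $\varpi$. By \eqref{eq:proj}, the projections onto $U,\overline U,\ell,\overline\ell$ preserve $L_\p$. So $\cK_\p$ is either the special orthogonal group of the unimodular lattice $L_\p\cap V_U$, or $\GL(L_\p\cap U)$. Let $a_\p\in\T(F_\p)$ act by $\varpi^{-1}$ on $\ell$ and by $\varpi$ on $\overline\ell$. Then $a_\p L$ is the Kneser neighbour of $L$ along the reduction of $\ell$ modulo $\p$, and it depends only on this reduction.

Let $\cK'_\p\subset\cK_\p$ be the stabilizer of that reduction. It stabilizes $a_\p L$ and has index at most $2Y^d$. It contains $\T(F_\p)\cap\cK_\p\cong\cO_\p^\times$, which realizes all spinor norms, respectively determinants, of $\cK_\p$. Hence $\cK_\p'$ and $\cK_\p$ have the same image in $\pi_0(\Hb)$.

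We write $(a\psi)(x)=\psi(xa)$ and $\lambda=Y^{-1/5}$.

\begin{lemma}\label{lem:gap}
Let $\p\in\cP$, and let $\psi_1,\psi_2\in L^2([\Hb])$ be $\cK_\p$-invariant with $\Av\psi_1=0$. Then $|\langle a_\p\psi_1,\psi_2\rangle|\leq\lambda\|\psi_1\|\|\psi_2\|$.
\end{lemma}

\begin{proof}
Write $a=a_\p$. The projection of $a\psi_1$ to the $\cK_\p$-invariant functions has squared norm $\int_{\cK_\p}\langle a^{-1}ka\psi_1,\psi_1\rangle\,dk$. The integrand depends only on the $\cK_\p$-orbit of the pair $(\ell,k\ell)$ modulo $\p$. Outside a set of $k$ of measure $O(Y^{-1})$, these two lines are non-orthogonal (in orthogonal type) or distinct (in unitary type). Such pairs form a single orbit. For them $a^{-1}ka\in\cK_\p b\cK_\p$, where $b=a^{-2}$ or $b=\diag(\varpi,\varpi^{-1},1,\dots,1)$ respectively. The element $b$ lifts to $\Ht(F_\p)$, and it suffices to show
\begin{equation}\label{eq:coef}
|\langle b\psi_1,\psi_1\rangle|\ll Y^{-1/2}\|\psi_1\|^2.
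\end{equation}

Each function $h\mapsto\psi_1(hx)$ on $[\Ht]$ has mean zero and is fixed by a hyperspecial subgroup at $\p$. So \eqref{eq:coef} is an instance of the uniform spectral gap, for which see \cite[\S4]{EMMV}. The two bounds we need are as follows.

Suppose first that $\dim U\geq5$ in orthogonal type or $\dim U\geq3$ in unitary type. Then $\Ht$ is absolutely almost simple of $F_\p$-rank at least two. By strong approximation there are no $\Ht(F_\p)$-invariant vectors of mean zero. By \cite[Thm.~1.1]{Oh}, spherical matrix coefficients at $b$ are then bounded by the Harish-Chandra function of $\mathrm{PGL}_2(F_\p)$ at $\diag(\alpha(b),1)$, for any root $\alpha$. Some root has $\alpha(b)=\varpi^{\pm2}$, and the resulting bound is $3/\mathrm N\p$.

In the remaining cases, $\Ht$ is the norm one group of a quaternion algebra over $F$ or over a quadratic \'etale $F$-algebra. At each place above $\p$, the element $b$ is $\diag(\varpi,\varpi^{-1})$. The Jacquet--Langlands correspondence and the bound $1/4$ towards the Ramanujan conjecture \cite{GJ} give \eqref{eq:coef}. When the \'etale algebra is $F\times F$, apply this separately to the part of mean zero in the first variable and to the part that depends only on the second.
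\end{proof}

\subsection{Large deviations}
Given distinct $\p_1,\dots,\p_{2k}\in\cP$, write $a_j=a_{\p_j}$ and define
\[
\phi_0=\phi,\qquad\phi_j=\tfrac12\big(\phi_{j-1}+\chi(a_j)\,a_j\phi_{j-1}\big).
\]
Then $|\phi_j|\leq1$ and $\Av\phi_j=0$. Translation invariance on $[\T]$ gives
\begin{equation}\label{eq:same}
\int_{[\T]}\chi\phi_{2k}=\int_{[\T]}\chi\phi.
\end{equation}
The function $\phi_{j-1}$ is $\cK_{\p_j}$-invariant. All $\phi_j$ are invariant under the group $\cK'$ obtained from $\cK$ by replacing each $\cK_{\p_j}$ with $\cK'_{\p_j}$.

\begin{lemma}\label{lem:ld}
Put $\tau=(3/4)^{k/4}$. If $\tau^2\leq\lambda$, then $\mu(|\phi_{2k}|>2\tau)\leq(4Y^{-1/20})^k$.
\end{lemma}

\begin{proof}
The first $k$ steps reduce the variance. Let $v_j=\sup\Av(\phi_j^2)$. The function $\Av(\phi_{j-1}\cdot a_j\phi_{j-1})$ on $\pi_0(\Hb)$ is $\cK'$-invariant, hence $\cK$-invariant. For each of its level sets $X$, apply Lemma~\ref{lem:gap} to $1_{Xa_j}\phi_{j-1}$ and $1_X\phi_{j-1}$. This bounds the function by $\lambda v_{j-1}$ in absolute value. So $v_j\leq\frac12(1+\lambda)v_{j-1}\leq\frac34v_{j-1}$, and by Chebyshev's inequality
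\begin{equation}\label{eq:support}
\Av\big(1_{\{|\phi_j|>\tau\}}\big)\leq\tau^{-2}(3/4)^k=\tau^2\leq\lambda\qquad(j\geq k).
\end{equation}

The last $k$ steps reduce a high moment of $\psi_j=\max(|\phi_j|-\tau,0)$. By convexity, $\psi_j\leq\frac12(\psi_{j-1}+a_j\psi_{j-1})$. Define $s$ by $(3/4)^s=\lambda$. For $x,y\geq0$ we have
\[
\Big(\frac{x+y}2\Big)^s\leq\lambda(x^s+y^s)+\lambda^{-1/2}(xy)^{s/2}.
\]
Indeed, if $\frac13\leq x/y\leq3$ then $(x+y)^2/4\leq\frac43xy$, and otherwise $(x+y)/2\leq\frac23\max(x,y)$.

Let $j>k$ and $g=\psi_{j-1}^{s/2}$. By \eqref{eq:support} and Cauchy--Schwarz, $(\Av g)^2\leq\lambda\Av(g^2)$. Lemma~\ref{lem:gap} then gives
\[
\langle a_jg,g\rangle\leq\|\Av g\|^2+\lambda\|g\|^2\leq2\lambda\|g\|^2.
\]
Hence $\int\psi_j^s\leq4\lambda^{1/2}\int\psi_{j-1}^s$. By Markov's inequality,
\[
\mu(\psi_{2k}>\tau)\leq\tau^{-s}(4\lambda^{1/2})^k=(4\lambda^{1/4})^k.\qedhere
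\]
\end{proof}

\section{A counting problem}\label{sec:count}

We must now show that the set in Lemma~\ref{lem:ld} is small for the measure on $[\T]$ as well. Let $\nu$ be the uniform probability measure on the finite group
\[
\cC=\T(F)\backslash\T(\A)/(\T(\A)\cap\cK).
\]
Fix a representative in $\T(\A)$ of each element of $\cC$. Fix also representatives $g_i$, $1\leq i\leq h_U$, of $[\Hb]/\cK$, and put $L_i=g_iL$. For $t\in\cC$ write
\[
\gamma_tt=g_{i(t)}k_t\qquad(\gamma_t\in\Hb(F),\ k_t\in\cK),
\]
and set $z_t=\gamma_t\ell\in Z(K)$ and $\cC_i=\{t:i(t)=i\}$. The \emph{reduction} of $z_t$ modulo $\p\in\cP$ is taken in the projective space of $L_{i(t)}/\p L_{i(t)}$. Over $F_\p$ we have $z_t=g_{i(t)}k_t\ell$. So, given $i(t)$, knowing this reduction is the same as knowing the coset $k_{t,\p}\cK'_\p$.

\subsection{Zariski density}
Put $u=\lfloor Y^{1/3}\rfloor$. In this subsection the exponents $\star$ may also depend on the parameter $b$.

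\begin{lemma}\label{lem:generate}
Let $b\geq1$, and let $A$ be large in terms of $b$. Let $\gamma_1,\dots,\gamma_u\in\Hb(F)$ have size $\leq R^b$, and let $\p_1,\dots,\p_u\in\cP$ be distinct. Suppose that $\gamma_jL$ agrees with $a_{\p_j}L$ at $\p_j$, and with $L$ at $\p_{j'}$ for $j'\neq j$. Then the Zariski closure $\mathbf S$ of $\langle\gamma_1,\dots,\gamma_u\rangle$ contains the derived group of $\Hb$.
\end{lemma}

\begin{proof}
Let $\mathcal D\subset\End(\End V)$ be the commutant of the operators $\Ad\gamma_j$. It has a basis in $\mathcal M=\End(\End L)$ of size $\leq R^\star$.

\emph{Step 1: $\mathcal D$ commutes with $\Ad\T$.} Decompose a basis element into $\T$-weights, $\Psi=\sum_{|w|\leq4}\Psi_w$, where $\ell$ has weight $1$. Since $\gamma_j$ fixes $\Psi$, at $\p=\p_j$ we have $\Psi\in\mathcal M_\p\cap a_\p\mathcal M_\p$. The lattice $\mathcal M_\p$ is the sum of its weight spaces, and $a_\p$ acts in weight $w$ by $\varpi^{-w}$. So $\Psi_w\in\varpi\mathcal M_\p$ for $w<0$.

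The Lie algebra element $B_\ell$ acts in weight $w$ by $w\beta_\ell$. Hence
\[
\prod_{w'\neq w}(B_\ell-w'\beta_\ell)\cdot\Psi=\beta_\ell^8\prod_{w'\neq w}(w-w')\,\Psi_w.
\]
The left side lies in $\mathcal M\otimes\cO_K$, and all its conjugates have norm at most $D^\star$. For $w<0$ it is divisible by $u$ distinct primes of $K$. As $2^u>D^\star$, it vanishes. Complex conjugation gives $\Psi_w=0$ for $w>0$ too.

\emph{Step 2: $\mathcal D$ commutes with $\operatorname{ad}\fh$, where $\fh=\operatorname{Lie}\Hb$.} Let $\fn$ be the subalgebra of those $X\in\fh$ for which $\operatorname{ad}X$ commutes with $\mathcal D$. By Step 1 it contains $B_\ell$. The algebra $\fh$ consists of the skew $X$ with $[X,B_U]=0$ and $X(B_U^2-\beta_U^2)=0$, so $\fn$ has a basis of size $\leq R^\star$. The commutant of $\fn$ in $\End V$ is closed under adjoints. It is therefore spanned by elements of $\cB(L,R^A)$ if $A$ is large.

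These elements commute with $B_\ell$, so they preserve $\ell$. Since $U=U_{R^A}(\ell,L)$, they are scalar on $U$. The Hermitian projection onto any $\fn$-submodule of $U$ commutes with $\fn$, so it too is scalar on $U$. Thus $U$ is an irreducible $\fn$-module.

Both $\fn_\C$ and $\fh_\C$ are sums of $\T$-weight spaces of weights $-1,0,1$. Let $z$ span $\ell$. By the Poincar\'e--Birkhoff--Witt theorem, the $\fn$-module generated by $z$ has weight zero part $\fn_{-1}z$. This module is $U$, so $\fh_{-1}z\subset\fn_{-1}z$. A skew map of weight $-1$ is determined by its value on $z$. Hence $\fn_{-1}=\fh_{-1}$, and by conjugation $\fn_1=\fh_1$. Finally, $\fh_{\pm1}$ and $B_\ell$ generate $\fh_\C$, which is $\mathfrak{so}(U)$ or $\mathfrak{gl}(U)$. So $\fn=\fh$.

\emph{Step 3.} Let $\fs=\operatorname{Lie}\mathbf S$. The projection of $\End V$ onto $\fs$ that is orthogonal for $\operatorname{tr}(X^*X')$ lies in $\mathcal D$. By Step 2, $\fs$ is an ideal of $\fh$. Suppose that it does not contain some $F$-simple ideal $\fh'$ of $[\fh,\fh]$. Then $[\fs,\fh']=0$, so the $\gamma_j$ generate a finite subgroup of $\GL_F(\fh')$. Such subgroups have bounded order. Hence $\Ad\gamma_j=\Ad\gamma_{j'}$ on $\fh'$ for some $j\neq j'$.

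At $\p=\p_j$, the lattice $\fh'_\p\cap\End(L_\p)$ is fixed by $\gamma_{j'}$, and it has the same image under $\gamma_j$ as under $a_\p$. So $a_\p$ fixes it. But $\T$ acts non-trivially on every simple ideal of $\fh_\C$, including both factors of $\mathfrak{so}_4$. Thus $a_\p$ has an eigenvalue $\varpi^{\pm1}$ on $\fh'_\p$, a contradiction.
\end{proof}

\begin{proposition}\label{prop:zariski}
Let $b\geq1$, and let $A$ be large in terms of $b$. For every $i$ and every irreducible subvariety $Z'\subsetneq Z$ over $\C$ of degree at most $R^b$,
\[
\nu\{t\in\cC_i:z_t\in Z'\}\leq R^{-b}.
\]
\end{proposition}

\begin{proof}
We use induction on $\dim Z'$, for all $b$ at once, starting from the empty variety. Let $X$ be the set in question, and suppose that $\nu(X)>R^{-b}$.

By \eqref{eq:primes} there are disjoint sets $\cP_1,\dots,\cP_u\subset\cP$ with at least $Y^{1/2}$ elements each. Let $e$ be the least integer with $Y^{e/4}\geq R^{b+1}$. Then $e\leq Y^{1/4}$, so $\cP_j$ has at least $(Y^{1/2}/e)^e\geq R^{b+1}$ subsets $I$ of cardinality $e$. Put $a_I=\prod_{\p\in I}a_\p$. A \emph{$j$-return} of $t\in X$ is an element $y=a_Ia_{I'}^{-1}$, with $I\neq I'$ two such subsets, for which $yt\in X$. The set of $t\in X$ without a $j$-return has pairwise disjoint translates under the $a_I$, so its measure is at most $R^{-b-1}$. Thus, outside a set of measure $uR^{-b-1}$, every $t\in X$ has a $j$-return for each $j$.

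Let $y$ be a return of $t$, and let $t'$ be the chosen representative of $yt$. Then $t'L=\xi ytL$ for some $\xi\in\T(F)$. The element $\gamma=\gamma_t(\gamma_{t'}\xi)^{-1}\in\Hb(F)$ satisfies
\begin{equation}\label{eq:return}
\gamma z_{t'}=z_t,\qquad\gamma L_i=\gamma_tytL.
\end{equation}
So $z_t\in Z'\cap\gamma Z'$. Since $L_i=\gamma_ttL$, the size of $\gamma$ relative to $L_i$ is at most $Y^{2e}\leq R^{8b+9}$.

There are at most $R^\star$ elements $\gamma$ of this size. If $\gamma Z'\neq Z'$, the components of $Z'\cap\gamma Z'$ have smaller dimension than $Z'$. By B\'ezout's inequality \cite[Ex.~8.4.2]{Ful}, their degrees add up to at most $R^{2b}$. Apply the induction hypothesis with a sufficiently large exponent in place of $b$. It shows that the $t\in\cC_i$ for which $z_t$ lies in any of these intersections have total measure at most $R^{-b-1}$.

As $(u+1)R^{-b-1}<R^{-b}$, some $t\in X$ has a $j$-return $y_j$ for every $j$, and all the associated elements $\gamma$ preserve $Z'$. Their conjugates $\gamma_t^{-1}\gamma\gamma_t$ preserve $\gamma_t^{-1}Z'$, and by \eqref{eq:return} they send $tL$ to $y_jtL$. Each $y_j$ is supported on $\cP_j$ and has component $a_{\p_j}$ at some $\p_j\in\cP_j$. The lattice $tL$ has the same spaces $U_r$ as $L$ by \eqref{eq:inv}, and it is preserved by $B_U$ and $B_\ell$. So Lemma~\ref{lem:generate} applies to $tL$. It shows that $\gamma_t^{-1}Z'$ is invariant under $\Ht(\C)$, which is transitive on $Z$. This contradicts $Z'\neq Z$.
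\end{proof}

\subsection{The determinant method}
Put $\eta=1/100$. Let $X\subset\cC_i$. Call $t\in X$ \emph{$\p$-heavy in $X$} if more than a fraction $Y^{-d+\eta}$ of the $t'\in X$ have $z_{t'}\equiv z_t$ modulo $\p$.

\begin{lemma}\label{lem:det}
Let $b\geq1$, and let $A$ be large in terms of $b$. Suppose that $X\subset\cC_i$ has $\nu(X)\geq R^{-b}$. Then the proportion $\alpha$ of pairs $(t,\p)\in X\times\cP$ with $t$ $\p$-heavy in $X$ tends to zero as $R\to\infty$, uniformly in all the data.
\end{lemma}

\begin{proof}
Choose coordinates on $V$ consisting of linear forms of bounded norm that are integral on $L_i$. The line $z_t$ is spanned by $\gamma_t(B_\ell^2+\beta_\ell B_\ell)v$ for some $v\in tL$ of bounded norm. The coordinates of this vector lie in $\cO_K$, and their conjugates are bounded by $D^\star$.

Put $e=\lfloor Y^{1-\eta/(2d)}\rfloor$ and $s=\binom{e+d}d\asymp Y^{d-\eta/2}$. Some $d+1$ of the coordinates are algebraically independent on the cone over $Z$. Choose $t_1,\dots,t_s\in X$ independently at random. Let $\Delta\in\cO_K$ be the determinant whose $j$-th row lists the $s$ monomials of degree $e$ in these coordinates, evaluated at the vector spanning $z_{t_j}$.

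Given the first $j-1$ rows, some non-zero combination of the monomials vanishes at the corresponding points. If row $j$ depends linearly on the earlier rows, then $z_{t_j}$ lies on the resulting hypersurface section of $Z$, whose degree is at most $2e$. Proposition~\ref{prop:zariski}, with exponent $b+1$, bounds the probability of this by $2e/R$. So $\Delta=0$ with probability at most $2es/R$.

Suppose that $\Delta\neq0$, and let $s_\p$ be the number of $j$ with $t_j$ $\p$-heavy. The heavy points have at most $Y^{d-\eta}$ different reductions. Rows with the same reduction are proportional modulo the chosen prime of $K$ above $\p$. So the matrix has corank at least $s_\p-Y^{d-\eta}$ modulo that prime, and the valuation of $\Delta$ there is at least as large. Therefore
\[
\sum_{\p\in\cP}(s_\p-Y^{d-\eta})\leq\log_2|\mathrm N_{K/\Q}\Delta|\ll se\log D.
\]
Divide by $s|\cP|$ and take expectations. This gives
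\[
\alpha\ll\frac{Y^{d-\eta}}s+\frac{e\log D}{|\cP|}+\frac{es}R.
\]
All three terms tend to zero. For the middle one, use \eqref{eq:primes} and $Y^{\eta/(2d)}\geq(\log R)^5$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}
By Lemma~\ref{lem:height}(2), $h_U\leq R^{b_1}$ for a constant $b_1\geq1$ that does not depend on $A$. Let $k$ be the least integer with $Y^{\eta k}\geq R^{b_1}$. Then $k\asymp\log R/\log\log R$, so the condition $\tau^2\leq\lambda$ of Lemma~\ref{lem:ld} holds. Also $Y^{2dk}\leq R^b$ with $b=201nb_1$. We fix $A$ so that Lemma~\ref{lem:det} holds for this $b$.

Choose distinct $\p_1,\dots,\p_{2k}\in\cP$ at random and, independently, $t\in\cC$ at random. Let the \emph{cell} $X_j(t)$ consist of the $t'\in\cC_{i(t)}$ with $z_{t'}\equiv z_t$ modulo $\p_1,\dots,\p_j$. Call step $j$ \emph{poor} if $\nu(X_{j-1}(t))\geq Y^{-2dk}$ and $t$ is $\p_j$-heavy in $X_{j-1}(t)$.

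Condition on $\p_1,\dots,\p_{j-1}$ and $X_{j-1}(t)$. This determines which earlier steps were poor. The point $t$ is then uniform on its cell, and $\p_j$ is uniform on a set containing at least half of $\cP$. By Lemma~\ref{lem:det}, step $j$ is poor with conditional probability at most some $\alpha_0=o(1)$. So the probability of at least $\eta k/d$ poor steps is at most $4^k\alpha_0^{\eta k/d}\leq2^{-k}$.

Fix primes for which the $t$ with that many poor steps have measure at most $2^{-k}$. For any other $t$, either some $X_j(t)$ has measure less than $Y^{-2dk}$, or each step that is not poor multiplies the measure of the cell by at most $Y^{-d+\eta}$. In both cases
\begin{equation}\label{eq:cell}
\nu(X_{2k}(t))\leq Y^{-2dk+3\eta k}.
\end{equation}

The cell $X_{2k}(t)$ corresponds to the pair $(i(t),k_t\cK')$, and $\phi_{2k}(t)=\phi_{2k}(g_{i(t)}k_t)$ is constant on it. The measure $\mu$ is a combination of the images of the Haar probability measures on the sets $g_i\cK$, each with weight $\gg h_U^{-1}$. By Lemma~\ref{lem:ld}, the number of cells on which $|\phi_{2k}|>2\tau$ is therefore
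\[
\ll h_U\,[\cK:\cK']\,(4Y^{-1/20})^k\leq Y^{\eta k}(2Y^d)^{2k}(4Y^{-1/20})^k.
\]
Those among them that satisfy \eqref{eq:cell} have total measure $\ll(16Y^{-1/100})^k\leq2^{-k}$. Together with \eqref{eq:same}, this gives
\[
\Big|\int_{[\T]}\chi\phi\Big|\leq\int_\cC|\phi_{2k}|\,d\nu\ll(3/4)^{k/4}+2^{-k}\ll\delta(R)
\]
for a suitable $c>0$. This proves Proposition~\ref{prop:key}, and hence Theorems~\ref{thm:periods}, \ref{thm:main} and~\ref{thm:main2}.\qed

\end{document}
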